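\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}
\setlist{topsep=3pt,partopsep=0pt,itemsep=1pt,parsep=0pt}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Lemma}{Lemma}

\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title{The Meszka--Nedela--Rosa conjecture on the chromatic index of Steiner triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture of Meszka, Nedela and Rosa from 2006 asserts that the blocks of any Steiner triple system of order $v>7$ can be partitioned into at most $(v+3)/2$ partial parallel classes when $v\equiv3\pmod 6$, and into at most $(v+5)/2$ when $v\equiv1\pmod 6$. We prove this for all sufficiently large $v$. Each of the two bounds is attained infinitely often, and the best previous upper bound was $v/2+O(v^{2/3-1/100})$. As a corollary, we determine the largest chromatic index of a Steiner triple system of order $v$ for every large $v\equiv3\pmod6$.
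\end{abstract}

\section{Introduction}

A \emph{Steiner triple system} of order $v$, or STS$(v)$, consists of a set $V$ of $v$ \emph{points} and a set $\B$ of $3$-subsets of $V$, called \emph{blocks}, such that any two points lie together in exactly one block. One exists if and only if $v\equiv1,3\pmod6$. Blocks that are mutually disjoint form a \emph{partial parallel class}. The \emph{chromatic index} of $(V,\B)$ is the least number of partial parallel classes that partition $\B$. Since a class has at most $\lfloor v/3\rfloor$ blocks, for $v>1$ the chromatic index is at least $(v-1)/2$ if $v\equiv3\pmod6$ and at least $(v+1)/2$ if $v\equiv1\pmod6$.

Two further classes are believed to be enough. We give the conjecture in the form stated in \cite{BCHW}, where it is credited to Rosa.

\begin{Conjecture}\textup{(Meszka, Nedela and Rosa, 2006) \cite{MNR}}\label{conj}
Every STS$(v)$ with $v>7$ has chromatic index at most $(v+3)/2$ if $v\equiv3\pmod6$, and at most $(v+5)/2$ if $v\equiv1\pmod6$.
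\end{Conjecture}

Neither bound can be lowered. There are infinitely many systems with $v\equiv1\pmod6$ that have no $(v-1)/3$ disjoint blocks (see \cite{BH}), and these need $(v+5)/2$ classes. For the other residue, Bryant, Colbourn, Horsley and Wanless proved the following.

\begin{Lemma}\textup{\cite[Theorem 1]{BCHW}}\label{L:lower}
For each $v\equiv3\pmod6$ with $v\notin\{3,9,45,75,129,513\}$, some STS$(v)$ has chromatic index at least $(v+3)/2$.
\end{Lemma}

The known general upper bounds come from the R\"odl nibble. The theorem of Pippenger and Spencer \cite{PS} gives $v/2+o(v)$, and that of Molloy and Reed \cite{MR} gives $v/2+v^{2/3+o(1)}$. The best bound to date is $v/2+O(v^{2/3-1/100})$, due to Kang, K\"uhn, Methuku and Osthus \cite{KKMO} (see also \cite{GK,survey}). By averaging, Conjecture~\ref{conj} implies Brouwer's conjecture that every STS$(v)$ has at least $(v-4)/3$ disjoint blocks, which Montgomery \cite{Mon} proved for large $v$. Our main result is as follows.

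\begin{Theorem}\label{thm:main}
There is an integer $v_0$ such that every STS$(v)$ with $v\geq v_0$ has chromatic index at most $(v+3)/2$ if $v\equiv3\pmod6$, and at most $(v+5)/2$ if $v\equiv1\pmod6$.
\end{Theorem}

Together with Lemma~\ref{L:lower}, this gives an exact value.

\begin{Corollary}
For all sufficiently large $v\equiv3\pmod6$, the largest chromatic index of an STS$(v)$ is $(v+3)/2$.
\end{Corollary}

In outline, the proof resembles the work of Feng, Horsley and Wang \cite{FHW} on Nov\'ak's conjecture. They apply the nibble to an auxiliary hypergraph so as to obtain an almost complete solution with a surplus, and then spend the surplus on exchanges that repair every omission. Here the surplus consists of two or three spare colours at each point. The main new step is Lemma~\ref{L:flex}, which shows that a nibble matching can be made to contain almost any requested edge without changing the set of vertices it covers. Its proof borrows the device of fixing coordinates to restore density, used for example in \cite{GLMWZ}. Carrying a remainder of bounded size through many exchanges is an idea from \cite{Mon}, and exchanges between pairs of classes were used by Bowtell and Montgomery \cite{BM} to decompose random Latin squares.

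\section{Preliminaries}

Throughout, $(V,\B)$ is an STS$(v)$ with $v$ large, and asymptotic notation refers to $v\to\infty$. We write $[k]=\{1,\ldots,k\}$. A hypergraph is \emph{linear} if no two edges share two vertices, and a \emph{matching} is a set of disjoint edges. We use the nibble through a special case of a theorem of Ehard, Glock and Joos.

\begin{Lemma}\textup{\cite[Theorem 1.2]{EGJ}}\label{L:nibble}
Let $r\geq2$, let $\epsilon=1/(100r^2)$ and let $D$ be sufficiently large. Consider a linear $r$-uniform hypergraph with maximum degree at most $D$ and at most $\exp(D^{\epsilon^2})$ edges, and a family of at most $\exp(D^{\epsilon^2})$ sets of edges, each of size at least $D^{3/2}$. Then there is a matching $M$ with $|M\cap E|\geq(1-D^{-\epsilon})|E|/D$ for each set $E$ in the family.
\end{Lemma}

Besides Chernoff's bound, we need two standard consequences of the bounded differences inequality and of Talagrand's inequality (see \cite[Chapter 7]{AS}).

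\begin{Lemma}\label{L:conc}
Let $Y$ be a function of independent random variables. Each of the following conclusions holds with probability $1-\exp(-\Omega(v^{1/3}))$.
\begin{itemize}
\item[\textup{(i)}] If changing the $i$th variable changes $Y$ by at most $c_i$, where $\sum c_i^2=O(1/v)$, then $|Y-\E Y|\leq v^{-1/3}$.
\item[\textup{(ii)}] If $Y$ is a nonnegative integer, $\E Y=O(v)$, changing one variable changes $Y$ by $O(1)$, and the event $Y\geq u$ can always be certified by the values of at most $2u$ variables, then $|Y-\E Y|\leq v^{2/3}$.
\end{itemize}
\end{Lemma}

\begin{Lemma}\label{L:CLL}
Let $\phi$ be a uniformly random function from a finite set to $[k]$ and, for $i\in[k]$, let $A_i$ be an event determined by $\phi^{-1}(i)$. Then $\P(\bigcap A_i)\leq\prod\P(A_i)^{1/2}$.
\end{Lemma}

\begin{proof}
Carlen, Lieb and Loss \cite{CLL} proved that $\E\prod_i f_i(\sigma(i))\leq\prod_i(\E f_i(\sigma(i))^2)^{1/2}$ for a uniformly random permutation $\sigma$ of $[k]$ and nonnegative functions $f_1,\ldots,f_k$. Take independent permutations $\sigma_w$ and put $\phi(w)=\sigma_w^{-1}(1)$. The indicator of $A_i$ is a function of the values $\sigma_w(i)$, so we may apply the inequality to each $w$ in turn.
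\end{proof}

The next lemma chooses disjoint representatives by means of an auxiliary hypergraph, as in \cite{FHW}, and also shows that such choices are not too rare.

\begin{Lemma}\label{L:pack}
Fix $h$. Let $A_j$, for $j\in J$, be independent random $h$-subsets of a set $W$, where $|J|\leq v$ and $|W|=O(v)$. Suppose that $\P(w\in A_j)=O(1/v)$ and $\P(w,w'\in A_j)=O(1/v^2)$ for all $j$ and all $w\neq w'$, and that $\sum_j\P(w\in A_j)\leq1$ for all but $o(v)$ elements $w$. Then, with probability at least $\exp(-O(v\sqrt{\log v}))$, some $|J|-o(v)$ of the sets $A_j$ are mutually disjoint.
\end{Lemma}

\begin{proof}
Let $L=\lceil\exp(\sqrt{\log v})\rceil$. Take $L$ independent copies of each $A_j$, and form an edge $\{j\}\cup A$ from each copy $A$. Delete the edges that contain one of the $o(v)$ excepted elements; their expected number is $o(Lv)$. Delete also all edges that share two vertices with another edge; their expected number is $O(L^2)$. By the bounds of Markov and Chernoff, with probability at least $1/2$ we are left with a linear hypergraph that has $L|J|-o(Lv)$ edges and maximum degree at most $(1+o(1))L$. By Lemma~\ref{L:nibble} it has a matching of size $|J|-o(v)$. There are at most $L^v$ ways to select one copy for each $j$, and each selection is distributed as $(A_j)_{j\in J}$. So the required probability is at least $L^{-v}/2$.
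\end{proof}

Let $a\circ b$ be the third point of the block containing distinct points $a$ and $b$, and let $a\circ a=a$. Then $(V,\circ)$ is a quasigroup. Our exchanges are built from two operations on a list of formal \emph{symbols}, each with a sign $\pm1$.
\begin{itemize}
\item A \emph{split} replaces a symbol $z$ of sign $\epsilon$ by new symbols $z',z''$ of sign $-\epsilon$.
\item A \emph{merge} replaces symbols $z',z''$ of sign $\epsilon$ by a new symbol $z$ of sign $-\epsilon$.
\end{itemize}
Either operation records a \emph{triple} $\{z,z',z''\}$ of sign $\epsilon$. A \emph{gadget} is a sequence of these operations. Its initial symbols are its \emph{roots} and its final symbols are its \emph{outputs}.

Given a point for each root, we \emph{evaluate} a gadget as follows. In a split, $z'$ is a uniformly random point and $z''=z\circ z'$. In a merge, $z=z'\circ z''$. The evaluation is \emph{proper} if the non-root symbols receive distinct points, none of which is the point of a root. Every triple is then a block.

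\begin{Lemma}\label{L:gadget}
For any nonempty list of roots, let $h'\in\{3,4,5\}$ be congruent modulo $3$ to the sum of their signs. There is a gadget with these roots and with $h'$ outputs, all of them non-roots of sign $+1$, such that
\begin{itemize}
\item[\textup{(i)}] each triple contains at most one root, and two triples share at most one symbol;
\item[\textup{(ii)}] if there are at least two roots, then each output is made by a merge; and
\item[\textup{(iii)}] whatever points the roots have, each non-root symbol is uniformly distributed, and any two non-root symbols are independent unless they are the pair made by splitting a root.
\end{itemize}
In particular, its evaluation is proper with probability $1-O(1/v)$.
\end{Lemma}

\begin{proof}
A merge preserves the sum of the signs modulo $3$, and a list of two or more symbols with nonzero sum modulo $3$ has two of equal sign. So any list with sum congruent to $\epsilon\in\{1,-1\}$ can be merged down to one symbol of sign $\epsilon$. In reverse, it can be produced from such a symbol by splits.

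Take a matrix over $\mathbb{Z}_3$ with $h'$ columns and one row for each root, in which the row sums are the signs of the roots and the column sums are $1$. Replace each entry $\pm1$ by a symbol of that sign and each entry $0$ by two symbols of opposite signs. Call these symbols \emph{atoms}. Produce the atoms of each row by splitting its root, and then merge the atoms of each column into an output. Two atoms of one entry cannot be merged with each other, so every symbol made by a merge involves atoms from at least two rows. Properties (i) and (ii) follow.

For a non-root $z$, let $\Lambda(z)$ be the set of atoms into which it is split or from which it is merged, with $\Lambda(z)=\{z\}$ for an atom. Then $z$ is a $\circ$-product in which each member of $\Lambda(z)$ occurs once. The points of all but any one of the atoms in a row correspond bijectively to the random choices in that row, so they are independent and uniform. No $\Lambda(z)$ contains a whole row, and hence $z$ is uniform.

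Now let $z,z'$ be distinct non-roots that are not the pair made by splitting a root. After possibly interchanging them, there is an atom in $\Lambda(z')\setminus\Lambda(z)$ whose row is not contained in $\Lambda(z)\cup\Lambda(z')$. Indeed, this union contains no row if neither symbol is made by a merge, and it meets at most two columns if both are. If only $z'$ is made by a merge, we take an atom outside the row of $z$. Conditional on the other atoms in the union, this atom is uniform. So $z'$ is uniform given $z$, which proves (iii). Finally, the pair made by splitting a root coincide with probability $1/v$.
\end{proof}

We fix one such gadget for each list of at most seven signs, and use no others.

\section{Proof of Theorem \ref{thm:main}}

Let $s=2$ if $v\equiv3\pmod6$ and $s=3$ if $v\equiv1\pmod6$. Let $C$ be a set of $q=(v-1)/2+s$ \emph{colours}. Define a linear $4$-uniform hypergraph $G$ with vertex set $\B\cup(V\times C)$ and edges
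\[[y,j]=\{y\}\cup\{(p,j):p\in y\}\qquad(y\in\B,\ j\in C).\]
A matching in $G$ is a colouring of some blocks in which each colour forms a partial parallel class. We must find one that leaves no block uncoloured. An uncovered vertex $(p,j)$ is a \emph{hole}, at the point $p$ and in the colour $j$. Each point is in $(v-1)/2$ blocks, so
\begin{equation}\label{E:holes}
\text{a point in exactly $d$ uncoloured blocks has exactly $d+s$ holes.}
\end{equation}
The elements of $V\cup C$ are called \emph{types}. The edge $[y,j]$ has four types, namely $j$ and the points of $y$. Put
\[\eta=10^{-5},\qquad\lambda=v^{-5\eta},\qquad K=\lceil v^{1-10\eta}\rceil,\qquad m=v^{1-19\eta},\qquad m_0=v^{1-20\eta}.\]
Let $k$ be an absolute constant, specified after Lemma~\ref{L:flex}. Call $S\subseteq V(G)$ \emph{regular} if, up to factors $1\pm v^{-1/3}$, it has $v/k$ vertices $(p,j)$ for each colour $j$, it has $v/(2k)$ blocks through each point, and all degrees in $G[S]$ are $v/(2k^3)$.

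The proof runs as follows. Lemma~\ref{L:flex} finds in any regular set an almost perfect matching that can be rearranged on request. In Lemmas~\ref{L:labels} and \ref{L:start} we partition $V(G)$ into $k$ regular sets, combine their matchings, and set aside $s$ holes at each point. We then colour the remaining blocks in a bounded number of rounds. Each round draws up a random plan of exchanges. The edges that the plan needs depend heavily on one another, but Lemma~\ref{L:spread} shows that those requested from any one regular set are well spread. So few requests fail, and Lemmas~\ref{L:execute} and \ref{L:round} show that the number of uncoloured blocks falls quickly.

\begin{Lemma}\label{L:flex}
For each regular set $S$ there are a matching $M$ in $G[S]$ and a set $\X$ of at most $v^{1-4\eta}$ types with the following properties.
\begin{itemize}
\item[\textup{(i)}] Among the vertices of $S$ not covered by $M$, there are $O(m_0)$ holes in each colour and $O(m_0)$ blocks through each point.
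\item[\textup{(ii)}] Let a \emph{request} consist of a type $\tau\notin\X$ and an edge of $G[S]$ of that type. There is a rule for answering requests in sequence which, knowing only $\tau$ and the earlier requests, either declares $\tau$ \emph{exhausted} or names $O(\lambda v^2)$ \emph{forbidden} edges. The request is \emph{granted} if $\tau$ is not exhausted and its edge is not forbidden. In any sequence of $u$ requests, $O(u/(\lambda K))$ types are declared exhausted, and the granted edges are distinct and lie in a matching that covers the same vertices as $M$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $E_\tau$ be the set of edges of $G[S]$ of type $\tau$. Up to a factor $1+O(v^{-1/3})$, its size is $v^2/(6k^4)$ for a colour and $v^2/(4k^4)$ for a point. Choose $\sigma$ uniformly from $\prod_\tau E_\tau^K$, so that $\sigma$ has $K$ \emph{coordinates} for each type. The expected number of coordinates whose edge contains a given vertex of $S$ is $(1+O(v^{-1/3}))\beta$, where $\beta=9kK/v$. Call a vertex \emph{hit} if it is in an edge of $\sigma$. Say that a coordinate \emph{clashes} if its edge meets the edge of another coordinate.

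For $w\in S$, let $Y_w$ count the edges of $G[S]$ through $w$ that have a hit vertex other than $w$. Since $G$ is linear and the coordinates are independent, each edge through $w$ is counted with probability $3\beta+O(\beta^2)$. Let $Y_\tau$ count the clashing coordinates whose edge is in $E_\tau$. Then $\E Y_\tau=O(K\beta)=O(m_0)$. One coordinate changes $Y_w$ by at most $4$ and $Y_\tau$ by at most $9$, and each object counted is certified by at most two coordinates. By Lemma~\ref{L:conc}(ii), for at least half of all $\sigma$ these variables are all within $v^{2/3}$ of their means.

For such a $\sigma$, delete the hit vertices from $G[S]$. All remaining degrees are $(1-3\beta+O(v^{-20\eta}))v/(2k^3)$. Apply Lemma~\ref{L:nibble} to the remaining edges of each type, with $D$ the maximum degree, and note that $20\eta<1/1600$. The resulting matching misses $O(m_0)$ of the remaining vertices $(p,j)$ for each colour $j$, and $O(m_0)$ of the remaining blocks through each point. (This is automatic for a type with fewer than $D^{3/2}$ remaining edges.) Adding the edges of the coordinates that do not clash gives a matching $M(\sigma)$ that satisfies (i).

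The set of vertices of $S$ missed by $M(\sigma)$ and the set of clashing coordinates both have size $O(m_0v)$. By the pigeonhole principle, both sets are constant on some family $\F$ containing a proportion $\exp(-O(m_0v\log v))$ of all $\sigma$. Let $Z$ be the common set of clashing coordinates, and let $M=M(\sigma)$ for any $\sigma\in\F$.

For an assignment $\alpha$ of edges to $|\alpha|$ of the coordinates, let $d(\alpha)$ be the proportion of its extensions that lie in $\F$. Choose $\alpha_0$ to maximize $d(\alpha)(1+\lambda)^{-|\alpha|}$. Comparison with the empty assignment gives $|\alpha_0|=O(\lambda^{-1}m_0v\log v)$. A coordinate is \emph{free} if it is unassigned and not in $Z$. Let $\X$ be the set of types with fewer than $K/2$ free coordinates under $\alpha_0$. Then $|\X|=O(v^{1-5\eta}\log v)$.

The rule maintains an assignment, initially $\alpha_0$, and treats a request of type $\tau$ as follows. For as long as some free coordinate of $\tau$ has a value that multiplies $d$ by at least $1+2\lambda$, it assigns such a value. If no free coordinate of $\tau$ remains, then $\tau$ is exhausted. Otherwise the rule takes the first free coordinate of $\tau$ and forbids the values that would multiply $d$ by less than $1/2$. If the request is granted, its edge is assigned to this coordinate. The multipliers have mean $1$ and are less than $1+2\lambda$, so at most $4\lambda|E_\tau|$ edges are forbidden.

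Suppose that $u'\leq u$ requests are granted and $t$ other coordinates are assigned. By the choice of $\alpha_0$,
\[(1+2\lambda)^t2^{-u'}\leq(1+\lambda)^{t+u'},\]
so $t=O(u/\lambda)$. Each exhausted type accounts for at least $K/2$ of these $t+u'$ assignments, which gives the stated bound. Finally, $d$ stays positive, so the last assignment extends to some $\sigma\in\F$. The granted edges occupy coordinates outside $Z$, and so they are distinct edges of $M(\sigma)$.
\end{proof}

There will be at most $T=3/\eta$ rounds. The requests in each round will be divided into at most $\rho$ \emph{roles}, where $\rho$ is an absolute constant that depends only on the gadgets fixed above. Call the elements of $[k]$ \emph{labels}. Set aside the labels $1,\ldots,T$, and give each role of each round its own $1/\eta$ further labels. All these labels are \emph{special}, and we take $k$ to be $100$ times their number. Fix a set $H$ of $n=\lceil v^{1/4}\rceil$ colours and a colour $\infty\notin H$.

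We shall label the vertices of $G$ so that the following \emph{experiments}, each of which lists boundedly many vertices, behave as expected. The fixed points and colours in each are distinct, except that roots may coincide.
\begin{itemize}
\item[(a)] Fix at most three points $p$, choose $j\in C$ uniformly, and list the pairs $(p,j)$.
\item[(b)] Fix at most five colours $j$, choose $p\in V$ uniformly, and list the pairs $(p,j)$.
\item[(c)] Fix a point $a$ and at most four colours $j$, choose $p\neq a$ uniformly, and list the block $\{a,p,a\circ p\}$ and the pairs $(p,j)$ and $(a\circ p,j)$.
\item[(d)] Fix a gadget, points for its roots, and at most three colours $j$. Evaluate the gadget. If the evaluation is proper, list its blocks and the pairs $(z,j)$ with $z$ a non-root.
\end{itemize}
A \emph{prescription} gives a nonempty set $A_i$ of permitted labels for each position $i$ in the list, and its \emph{density} is $\prod(|A_i|/k)$. An improper evaluation meets no prescription.

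\begin{Lemma}\label{L:labels}
There is a function $\phi:V(G)\to[k]$ with the following properties.
\begin{itemize}
\item[\textup{(i)}] Each $S_i=\phi^{-1}(i)$ is regular, and $M_i$ and $\X_i$ can be chosen for it as in Lemma~\ref{L:flex} so that each colour lies in fewer than $1/\eta$ of the sets $\X_i$.
\item[\textup{(ii)}] For each point $p$, the label $\phi(p,b)$ is special for at most half of the colours $b\in H$.
\item[\textup{(iii)}] Each experiment meets each prescription with probability within $o(1)$ of its density.
\item[\textup{(iv)}] In \textup{(d)}, suppose there are at least two roots, condition on the point of one output $z$, and omit the pairs $(z,j)$ from the list. Then each prescription is met with probability at most its density plus $o(1)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose $\phi$ uniformly. By Chernoff's bound and the linearity of $G$, with probability $1-o(1)$ all the $S_i$ are regular and (ii) holds. The probabilities in (iii) and (iv) are functions of $\phi$ whose means satisfy the stated estimates. In each case a given vertex is listed with probability $O(1/v)$; for (d) and (iv) this follows from Lemma~\ref{L:gadget}. These listing probabilities have bounded sum, and they bound the effect of changing one label. So Lemma~\ref{L:conc}(i) and a union bound over polynomially many cases give (iii) and (iv) with probability $1-o(1)$.

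Fix an outcome of Lemma~\ref{L:flex} for every regular $S$, write $\X(S)$ for its set of types, and put $\X(S)=\emptyset$ for all other $S$. Permutations of $C$ act as automorphisms of $G$. Take independent uniformly random permutations $\pi_i$ of $C$, and use for $S_i$ the image under $\pi_i^{-1}$ of the outcome fixed for $\pi_iS_i$. Let $\delta_j=\P(j\in\X(S_1))$, so that $\sum_{j\in C}\delta_j\leq v^{1-4\eta}$. For a colour $j$ and a set $I$ of $1/\eta$ labels, Lemma~\ref{L:CLL} and Jensen's inequality give
\[\P(j\in\X_i\text{ for all }i\in I)\leq\E\prod_{i\in I}\delta_{\pi_i(j)}^{1/2}\leq\bigl(v^{1-4\eta}/q\bigr)^{1/(2\eta)}=O(v^{-2}).\]
A union bound over $j$ and $I$ completes the proof.
\end{proof}

Fix such a $\phi$. Let $X$ be the set of points in $\X_1\cup\cdots\cup\X_k$, so $|X|=O(v^{1-4\eta})$. Let $R_t=\{p:\phi(p,\infty)=t\}$ for $t\in[T]$, and let $R_0$ consist of all other points.

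At each point $p$ we designate exactly $s$ vertices $(p,j)$ as \emph{slots}. If $p\notin R_0$, one of them is $(p,\infty)$. All other slots have the form $(p,b)$ with $b\in H$ and $\phi(p,b)$ not special. Choosing these at random and using Lemma~\ref{L:labels}(ii), we may assume that each colour in $H$ has $O(v^{3/4})$ slots.

Call a matching in $G$ \emph{$t$-good} if
\begin{itemize}
\item it contains $M_i$ whenever $i$ belongs to a role of a round later than round $t$;
\item it leaves $O(m_0v)$ blocks uncoloured, $O(m)$ through each point and none meeting $X$; and
\item each colour has $O(m)$ holes that are not slots.
\end{itemize}
The implied constants may grow with $t$, which is harmless because $t\leq T$.

\begin{Lemma}\label{L:start}
There is a $0$-good matching in which every slot is a hole.
\end{Lemma}

\begin{proof}
Take $M_1\cup\cdots\cup M_k$ and delete the edges that cover slots. No $M_i$ belonging to a role is affected. The deleted edges of colour $\infty$ have only slots as their vertices $(p,\infty)$, and each point lies in at most $n+1$ deleted blocks. So each point is in $O(m_0)$ uncoloured blocks, and each colour has $O(m_0)$ holes that are not slots.

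It remains to colour the blocks that meet $X$, which we do by repeated exchanges. Call a point \emph{heavy} if the number of uncoloured blocks through it has grown by at least $m_0$. Call a colour \emph{heavy} if it has served at least $m_0$ times as $j'$ below. There will be $O(|X|m_0)$ exchanges, so only $O(|X|)=o(v)$ points and colours are heavy at any time.

Let $x=\{p,a,b\}$ be uncoloured with $p\in X$. By \eqref{E:holes} there is a hole $(p,j)$ that is not a slot. Choose a colour $j'$ that is not heavy and appears on a block $x'=\{p,a',b'\}$, in such a way that
\begin{itemize}
\item none of $(p,j'),(a,j'),(b,j'),(a',j),(b',j)$ is a slot or has a special label;
\item $a'$ and $b'$ are neither heavy nor in $X$; and
\item for each $(z,c)\in\{(a,j'),(b,j'),(a',j),(b',j)\}$, if a block of colour $c$ contains $z$, then its other two points are neither heavy nor in $X$.
\end{itemize}
By Lemma~\ref{L:labels}(iii), the first condition excludes at most $0.03q+0.01v+o(v)$ colours. All the other requirements exclude $o(v)$ colours, so $j'$ exists. Uncolour the at most four blocks in the last condition, give $x'$ the colour $j$, and give $x$ the colour $j'$.

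This exchange covers no slot and alters no $M_i$ belonging to a role. It reduces the number of incidences between $X$ and the uncoloured blocks, so the process ends after $O(|X|m_0)$ exchanges. It creates $O(1)$ holes, all in the colours $j,j'$ and none at a point of $X$. Hence each colour serves $O(m_0)$ times as $j$, and the final matching is $0$-good.
\end{proof}

We now describe round $t$. It begins with a $(t-1)$-good matching that leaves $N\geq1$ blocks uncoloured, and it is of one of four \emph{kinds}.
\begin{center}
\begin{tabular}{c|l|l|c}
kind & assumption & hubs & $R$\\\hline
I & none & $n$ for each batch & $\emptyset$\\
II & $N=O(v)$ and all slots are holes & $H\cup\{\infty\}$ & $R_0$\\
III & $N=o(v)$ and all slots at points of $R_t$ are holes & $H\cup\{\infty\}$ & $R_t$\\
IV & $N\leq m$ and all slots at points of $R_t$ are holes & $\{\infty\}$ & $R_t$
\end{tabular}
\end{center}

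\medskip\noindent\textbf{Hubs and links.}
For each uncoloured block $x$ and each $a\in x$, select a hole $(a,j_{x,a})$ that is not a slot. By \eqref{E:holes} these \emph{selected holes} can be taken distinct. In kind I, divide the uncoloured blocks into $\lceil N/(mn)\rceil$ \emph{batches} of size $O(mn)$, and give the batches disjoint sets of $n$ colours as their \emph{hubs}. This uses $o(v)$ colours. In the other kinds there is one batch, with the hubs shown in the table.

The following is done for each batch separately. The colours other than its hubs are \emph{leaves}. Assign a hub $r(j)$ to each leaf $j$, and put $r(j)=j$ when $j$ is a hub. In kinds I--III, do this by listing the leaves in decreasing order of their numbers of selected holes for the batch and dealing them cyclically to $n$ hubs, using $H$ in kinds II and III. Each of these hubs receives $O(v/n)$ leaves, which have $O(m)$ of the batch's selected holes in total.

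A \emph{link} is a pair $\{j,r(j)\}$ with $j$ a leaf, or a pair of hubs. One end of each link is called \emph{lower} and the other \emph{upper}, and a leaf is always lower. Each link carries a list of \emph{open points}, initially empty.

\medskip\noindent\textbf{The plan.}
The plan consists of requests, which are edges we hope to remove, and \emph{offers}, which are edges we hope to add. To \emph{move} a block $y$ from $c$ to $c'$ is to request $[y,c]$ and offer $[y,c']$.

To \emph{run} a link with at most two signed points as \emph{inputs}, take the gadget whose roots are the inputs and the open points, the latter with sign $+1$, and choose a proper evaluation. Move its blocks of sign $+1$ from the upper end to the lower end, and its blocks of sign $-1$ in the other direction. Its outputs replace the open points. To \emph{send} points from $c$ to $c'$ is to run the link $\{c,c'\}$ with these points as inputs, with sign $+1$ if $c$ is lower and $-1$ otherwise. The block containing such an input is thus moved from $c'$ to $c$.

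First perform the following \emph{block task} for each uncoloured block $x$ in turn. Choose a leaf $g$ different from the three colours $j_{x,a}$, and a block $y_a$ through each $a\in x$. Offer $[x,g]$, and move each $y_a$ from $g$ to $j_{x,a}$. Then, for each $a\in x$, send the two points of $y_a\setminus\{a\}$ together along the successive links of the path
\[g,\ r(g),\ r(j_{x,a}),\ j_{x,a},\]
with repeated terms omitted.

In kinds II--IV, next perform a \emph{closing task} for each leaf $j$ whose link has been run. Run this link once more, without inputs, requiring all outputs to lie in $R$. In kinds III and IV they must also differ from the outputs of all earlier closing runs. In kind IV, call these open points \emph{settled}. In kinds II and III, choose for each output $z$ a uniformly random slot $(z,b)$ with $b\in H$. Unless that slot has been chosen before, send $z$ from $b$ to $r(j)$ and call $z$ settled.

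The \emph{first step} of a task is the choice of $g$ and the $y_a$, or else the closing run together with the choice of slots. Each later run in the task is a further \emph{step}. By allowing void steps, we give every task ten steps in a fixed pattern. There are $O(N)$ steps in all.

\medskip\noindent\textbf{Roles and random choices.}
There are four classes of requests:
\begin{itemize}
\item[(1)] the requests $[y_a,g]$;
\item[(2)] those from gadget triples with no root;
\item[(3)] those from gadget triples containing an input;
\item[(4)] those from gadget triples containing an open point as a root.
\end{itemize}
A request $[y_a,g]$ is given type $a$, and every other request is given its colour as its type. In classes (1)--(3), the role of a request records its class, the sort of task, the position of its step in the task, and its own position in the step. In class (3) this last position is that of the input. In class (4), the role records the class, the position of the open point in its list, and the parity of the number of earlier runs of the link. Thus each role occurs at most once per step, and in classes (1)--(3) at most once per task.

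A request of type $\tau$ is required to be an edge of $G[S_i]$, where $i$ is the first label of its role with $\tau\notin\X_i$. This label exists by Lemma~\ref{L:labels}(i) and because uncoloured blocks avoid $X$. We enforce the requirement as follows.
\begin{itemize}
\item Choose $g$ uniformly among the permitted leaves for which the three vertices $(a,g)$ have the required labels.
\item Choose $y_a=\{a,p,a\circ p\}$ by taking $p$ uniformly, conditional on the required labels for $y_a$ and for the vertices $(p,c)$ and $(a\circ p,c)$ with $c$ on the path.
\item In a run, evaluate the gadget conditional on properness and on the required labels for its blocks and for the vertices $(z,c)$, where $z$ is a non-root and $c$ is an end of the link. If $z$ is an output and $c$ is upper, this means the label needed for the class (4) request through $z$ in the next run of the link.
\item In a closing run, replace this last condition on outputs by those stated in the task. In kinds II and III, also require $(z,r(j))$ to have the label needed when $z$ is sent. This label is special, so $b\neq r(j)$.
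\end{itemize}
Each listed vertex is subject to at most one label condition, and membership of $z$ in $R$ is a condition on $\phi(z,\infty)$. In kinds III and IV only $O(N)=o(v)$ earlier outputs must be avoided. Hence, by Lemma~\ref{L:labels}(iii),
\begin{equation}\label{E:cond}
\text{each of these choices is conditioned on an event of probability $\Omega(1)$.}
\end{equation}
No other coincidences between different steps are avoided.

Submit the requests in order to the rules of Lemma~\ref{L:flex}. Call a request of type $\tau$ \emph{rejected} if its edge is forbidden, or if its block contains a point other than $\tau$ that lies in $X$ or in the blocks of at least $m$ earlier requests of the same role. Call it \emph{lost} if it is rejected or its type is declared exhausted.

\begin{Lemma}\label{L:spread}
For any role and any step, conditional on the earlier requests of that role, the probability that the step makes a rejected request of that role is $O(v^{-\eta})$.
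\end{Lemma}

\begin{proof}
The earlier requests of the role determine, for each type $\tau$, which edges would be rejected. There are $|X|+O(N/m)=O(v^{1-\eta})$ points that cause rejection, and each of them other than $\tau$ is in the blocks of at most $v$ edges of type $\tau$. So $O(v^{2-\eta})$ edges of type $\tau$ would be rejected. It is therefore enough to reveal information that determines the earlier requests of the role and the type of the present one, and given which any particular edge is requested with probability $O(v^{-2})$. We use \eqref{E:cond} and Lemma~\ref{L:gadget} throughout.

In class (1), reveal all earlier steps. Then $g$, and $y_a$ given $g$, each take any given value with probability $O(1/v)$. In class (2), again reveal all earlier steps. Before conditioning, two symbols of the triple are independent and uniform, so any given block occurs with probability $O(v^{-2})$.

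In classes (3) and (4) the triple comes from splitting a root. Given all earlier steps, it is any particular block through that root with probability $O(1/v)$. So it suffices that the root takes any given value with probability $O(1/v)$. In class (3), reveal all earlier tasks and, in a block task, the colour $g$. The input is chosen in the first step of the present task and has the required distribution.

In class (4), the first steps of the tasks so far determine which link is being run and which step was its previous run. That previous run is not a closing run. Reveal all earlier steps except that one. The class (4) requests of the hidden run have the opposite parity, so all earlier requests of our role are revealed. The distribution of no intervening step depends on the hidden evaluation, because its outputs have not yet been used. So the hidden evaluation still has the distribution with which it was chosen, and each of its outputs takes any given value with probability $O(1/v)$.
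\end{proof}

Call the plan \emph{balanced} if each colour occurs in $O(m)$ requests, with a suitably large implied constant.

\begin{Lemma}\label{L:execute}
Suppose the plan is balanced, has $u$ rejected requests, and ends with $u'$ unsettled open points. Then there is a $t$-good matching that leaves $O(u+u'+Nv^{-\eta})$ blocks uncoloured and covers no slot at a point outside $R$ that was a hole before the round.
\end{Lemma}

\begin{proof}
Each type is given to $O(m)$ requests. By Lemma~\ref{L:flex}(ii), the number of lost requests is at most $u+O(mN/(\lambda K))=u+O(Nv^{-4\eta})$.

Define the \emph{excess} of a vertex to be the number of offers containing it minus the number of requests containing it. Consider all the runs of one link. Every symbol other than an input or a final open point lies in one triple of each sign, and so contributes nothing. A point $p$ sent from $c$ to $c'$ contributes $+1$ at $(p,c)$ and $-1$ at $(p,c')$. A final open point contributes $+1$ in the upper colour and $-1$ in the lower colour.

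The first step of the task for $x$ contributes $+1$ at $x$ and at its three selected holes. For each $p\in y_a\setminus\{a\}$, it also contributes $-1$ at $(p,g)$ and $+1$ at $(p,j_{x,a})$, and sending $p$ along its path cancels both. A settled point $z$ of a leaf $j$ contributes $+1$ at $(z,r(j))$. In kind IV this vertex is a slot, and in kinds II and III sending $z$ transfers the contribution to a slot. Different settled points use different slots.

Let $Q$ consist of the uncoloured blocks, the selected holes and the slots used by settled points. All vertices of $Q$ are uncovered. We have shown that the excess is at most $1$ on $Q$ and at most $0$ elsewhere, apart from further contributions totalling at most $u'$.

Replace each $M_i$ of this round by a matching on the same vertices that contains all its granted edges. Delete from the resulting matching all requests that are not lost. These are disjoint edges; let $Q'$ be the set of their vertices. Cancel both the request and the offer of each move whose request is lost. Each cancellation raises the excess of at most four vertices by one. We can therefore discard $O(u+u'+Nv^{-\eta})$ further offers so that the remaining offers are disjoint and lie in $Q\cup Q'$. Add the remaining offers to the matching.

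Every block that is now uncoloured belongs to one of the further discarded offers. There are $O(N)$ offers in all, so there are still $O(m_0v)$ uncoloured blocks. Each of them either was uncoloured before or is the block of a request that was not rejected. Hence they avoid $X$, and each point lies in $O(m)$ of them. All new holes lie in $Q'$, so there are $O(m)$ in each colour. The matchings $M_i$ of later rounds are untouched, and the only old holes now covered are in $Q$.
\end{proof}

\begin{Lemma}\label{L:round}
The plan can be chosen so that the number of blocks left uncoloured in Lemma~\ref{L:execute} is
\[O(Nv^{-\eta}+v),\qquad o(v),\qquad O(Nv^{-\eta}+v^{1/2}),\qquad O(Nv^{-\eta})\]
in rounds of kinds \textup{I, II, III} and \textup{IV} respectively.
\end{Lemma}

\begin{proof}
The colours $g$ of the block tasks are independent, and each takes any given value with probability $O(1/v)$. By Chernoff's bound, with probability $1-o(1)$ each colour is $g$ or $r(g)$ in $O(m)$ tasks. (In kind IV there are at most $m$ block tasks anyway.) Each colour is $j_{x,a}$ or $r(j_{x,a})$ in $O(m)$ tasks. It is involved in $O(v^{3/4})$ closing tasks in kinds II and III, and in $O(m)$ in kind IV. So, with probability $1-o(1)$, the block tasks ensure that the plan is balanced however the closing tasks turn out.

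By Lemma~\ref{L:spread} and Markov's inequality, with probability at least $1/2$ there are $O(Nv^{-\eta})$ rejected requests. Each link has at most five open points. In kind I there are $O(v)$ links for each batch, and hence $O(Nv^{-\eta}+v)$ in total. In kind III only the $O(n^2)$ links between hubs have unsettled points. In kind IV there are no unsettled points. Lemma~\ref{L:execute} now gives the result for these three kinds.

Consider kind II, and condition on an outcome of the block tasks that ensures balance. Let $J$ be the set of leaves that have a closing task. The first steps of these tasks are now independent. Since all slots are holes, \eqref{E:holes} shows that every other hole is selected. A leaf has no slots, so its number of selected holes is congruent to $v$ modulo $3$. Its link receives two inputs of sign $-1$ for each of its selected holes, and six inputs of sign $+1$ whenever the leaf serves as $g$. The sum of these signs is congruent to $v$ modulo $3$. So each closing run has exactly $h=s+1$ roots and $h$ outputs.

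Let $\theta=1-T/k\geq0.99$, so that $|R_0|=(\theta+o(1))v$. An output $z$ for the leaf $j$ is confined to the set $A_z$ of points $p\in R_0$ for which $(p,j)$ and $(p,r(j))$ have two prescribed labels. By Lemma~\ref{L:labels}(iii) and (iv),
\[\P(z=p)\leq(1+o(1))\frac{k^2}{\theta v}\qquad\text{for }p\in A_z.\]
If $z'$ is an output for a leaf with a different hub, then $|A_z\cap A_{z'}|=(\theta k^{-4}+o(1))v$ by experiment (b). Hence $\sum_p\P(z=p)\P(z'=p)\leq(1+o(1))/|R_0|$. For each of the $O(v^2/n)$ other pairs $(z,z')$ this sum is $O(1/v)$. Let $f(p)=\sum_z\P(z=p)$, summed over the outputs of all closing runs. Then $\sum_pf(p)=h|J|$, and so
\[\sum_{p\in R_0}\Bigl(f(p)-\frac{h|J|}{|R_0|}\Bigr)^2=\sum_{p\in R_0}f(p)^2-\frac{h^2|J|^2}{|R_0|}=o(v).\]
Since $|J|\leq q$ and $s\geq2$,
\begin{equation}\label{E:room}
\frac{h|J|}{|R_0|}\leq\frac{s+1}{1.98}+o(1)<s-\frac13.
\end{equation}
Thus $f(p)\leq s$ for all but $o(v)$ points. Each of the $s$ slots at $p\in R_0$ is chosen $f(p)/s$ times in expectation. By \eqref{E:cond} and Lemma~\ref{L:gadget}, a closing task chooses a given slot with probability $O(1/v)$ and a given pair of slots with probability $O(1/v^2)$.

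So Lemma~\ref{L:pack} applies to the sets of slots chosen by the closing tasks. The links between hubs have only $O(n^2)$ open points. Averaging over the block tasks, we see that with probability at least $\exp(-O(v\sqrt{\log v}))$ the plan is balanced and has $o(v)$ unsettled open points.

Now let $u=v/(\log v)^{1/4}$. If at least $u$ requests are rejected, then at least $u/\rho$ of them share a role. There are $O(v)$ steps, so by Lemma~\ref{L:spread} this has probability at most
\[\rho\,2^{O(v)}\bigl(O(v^{-\eta})\bigr)^{u/\rho}=\exp\bigl(-\Omega(v(\log v)^{3/4})\bigr).\]
This is less than the previous probability. So some balanced plan has $o(v)$ rejected requests and $o(v)$ unsettled open points, and Lemma~\ref{L:execute} finishes the proof.
\end{proof}

\vspace{0.3cm}
\noindent{\bf Proof of Theorem \ref{thm:main}}\ \ Begin with the matching of Lemma~\ref{L:start} and apply Lemma~\ref{L:round} repeatedly, stopping if all blocks are coloured. After $1/\eta$ rounds of kind I there are $O(v)$ uncoloured blocks, and all slots are still holes. One round of kind II leaves $o(v)$ uncoloured blocks. Twenty rounds of kind III then leave $O(v^{1-20\eta})$, which is less than $m$. Finally, $1/\eta$ rounds of kind IV leave $O(m/v)$ uncoloured blocks, and hence none. There are at most $T$ rounds, and the sets $R_0,\ldots,R_T$ are disjoint, so each round finds the slots it needs uncovered. Thus $\B$ is the union of $q=(v-1)/2+s$ partial parallel classes. \qed

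\section{Concluding remarks}

Inequality \eqref{E:room} explains the two bounds in Conjecture~\ref{conj}. After its closing task a typical colour misses three points if $v\equiv3\pmod6$ and four if $v\equiv1\pmod6$. The colours then need about $3v/2$ or $2v$ holes in total, and $sv$ are available. The values $s=2$ and $s=3$ are the least that leave room to spare.

Our $v_0$ is very large, and Conjecture~\ref{conj} remains open in general below it. The proof of Lemma~\ref{L:flex} makes little use of the block size, but Lemma~\ref{L:gadget} depends on it, since a merge replaces two symbols by one only when blocks have three points. It would be interesting to know how far the chromatic index of a Steiner system with blocks of size four can exceed $(v-1)/3$.

\end{document}
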